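# Logarithmic stability in Gel'fand's inverse problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that local or boundary spectral data with error $\delta$ determine a compact Riemannian manifold of bounded geometry up to Gromov–Hausdorff distance $C|\log\delta|^{-\alpha}$. The best previous general estimates were double logarithmic. The result also holds for heat kernel data, for which we show that a single logarithm is optimal. The main step is a logarithmic unique continuation estimate for waves that holds up to the light cone.

## 1. Introduction

### Previous results

Gel'fand's problem is to recover a Riemannian manifold from its Laplace eigenvalues and the values of its eigenfunctions on the boundary, or on a small ball. Uniqueness is due to Belishev and Kurylev [BK], together with Tataru's unique continuation theorem [T]. Hölder stability is known under geometric hypotheses, for example for generic simple metrics [SU], and for heat data with sources throughout the manifold [FILLN].

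In general, the best known estimate for data with error $\delta$ is
$$d_{GH}(M_1,M_2)\le C(\log|\log\delta|)^{-\alpha}.$$
It is due to Bosi, Kurylev and Lassas [BKL] for interior data, and to Burago, Ivanov, Lassas and Lu [BILL] for boundary data. Both papers leave open whether the double logarithm is optimal. Honda and Lu [HL], who prove continuity without a rate under Ricci bounds, still record the double logarithm as the known general rate in 2026.

The second logarithm comes from unique continuation. At distance $h$ from the light cone, logarithmic stability holds [LL], but the best known constant is $h^{-N/h^4}$, obtained by Filippas and Oksanen in Euclidean space [FO]. They deduce a double logarithmic estimate up to the cone and ask whether it is optimal.

We remove the second logarithm in all three problems.

### Setting

Let $n\ge2$. Let $\mathcal X$ be the class of smooth complete $n$-manifolds without boundary with $|\mathrm{Sec}|\le K$ and injectivity radius at least $i_0$. We consider compact connected manifolds $M$ of diameter at most $D$, in two cases.

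**(I) Interior data.** Here $M=X\in\mathcal X$. The observation set $\Gamma=\{z\in\mathbb R^n:|z|<r_0\}$ carries Lebesgue measure and is identified with a ball of $M$ by normal coordinates. We take $r_0<\min(1,i_0/2,\pi/(2\sqrt K))$.

**(B) Boundary data.** Here $\Gamma=\partial M$, and the boundaries of the two manifolds being compared are identified by an isometry. As in [BILL], the curvature is bounded in $C^5$ and the second fundamental form in $C^4$. The injectivity radii of the interior and of $\Gamma$, and the width of the boundary normal collar, are bounded below.

In case (B), extend the metric across $\Gamma$ in boundary normal coordinates and let it become a product on an attached cylinder. The curvature remains bounded and the volumes of small balls remain bounded below. By [CGT], $M$ is thus a domain in some $X\in\mathcal X$, with uniform $K,i_0$. The metric is uniformly $C^3$ in a collar $\Gamma\times(-r_0,r_0)$, whose last coordinate $x_n$ is the signed distance, positive in $M$. The distances $d_M$ and $d_X$ are uniformly comparable on $M$.

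Let $L=-\Delta$ on $M$, with the Neumann condition in case (B), and let $R$ denote restriction to $\Gamma$. Define
$$\operatorname{err}(M_1,M_2)=\sup_{1\le t\le2}\|R_1e^{-tL_1}R_1^*-R_2e^{-tL_2}R_2^*\|_{L^2(\Gamma)\to L^2(\Gamma)}.$$
Constants $c,C$ and smallness thresholds depend only on the a priori bounds, unless stated otherwise. Throughout, $0<\delta\le1/2$.

### New results

**Theorem 1.** There is $\alpha=\alpha(n)>0$ such that, in both cases,
$$\operatorname{err}(M_1,M_2)\le\delta\quad\Longrightarrow\quad d_{GH}(M_1,M_2)\le C|\log\delta|^{-\alpha}.$$

**Corollary 2.** Suppose that, for some orthonormal eigenbases and all $j\le J$,
$$\Big|\sqrt{\lambda_j^1}-\sqrt{\lambda_j^2}\Big|\le\delta,\qquad \|\varphi_j^1-\varphi_j^2\|_{L^2(\Gamma)}\le\delta .$$
Then $d_{GH}(M_1,M_2)\le C(|\log\delta|^{-\alpha}+J^{-2\alpha/n})$. Data that are $\delta$-close in the sense of [BKL] or [BILL] give $d_{GH}\le C|\log\delta|^{-\alpha}$.

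In particular, $J$ exact eigenpairs determine the manifold at a polynomial rate in $J$. The previous rate was a power of $1/\log\log J$. In case (I) we also need no bounds on derivatives of the curvature.

**Theorem 3.** In both cases, with suitable fixed a priori bounds, for every small $\delta$ there are $M_1,M_2$ with $\operatorname{err}(M_1,M_2)\le\delta$ and $d_{GH}(M_1,M_2)\ge c|\log\delta|^{-10n-40}$.

For $X\in\mathcal X$ and real $V\in L^\infty(X)$, put $P=\partial_t^2-\Delta+V(x)$. Let $\omega\subset X$ be bounded and open. Assume that, for every small $h$, each point of $\omega$ is within $O(h)$ of a ball of radius $h$ contained in $\omega$. Balls and Lipschitz domains have this property. Put $\mathcal D_T=\{|t|+d(x,\omega)<T\}$.

**Theorem 4.** If $\|u\|_{H^1(\mathcal D_T)}\le1$ and $\|u\|_{L^2((-T,T)\times\omega)}+\|Pu\|_{L^2(\mathcal D_T)}\le\delta$, then for $0<h<T$,
$$\|u\|_{L^2(\mathcal D_{T-h})}\le \frac{Ch^{-N'}}{|\log\delta|},\qquad \|u\|_{L^2(\mathcal D_T)}\le \frac{C}{|\log\delta|^{\alpha'}}.$$
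Here $N',\alpha'>0$ depend only on $n$, and $C$ may also depend on $\omega,T,\|V\|_\infty$.

We do not determine the best exponents. Theorem 3 concerns heat data. We claim no lower bound for the stronger notions of closeness that compare a power of $1/\delta$ many eigenvalues.

### Method and credit

We start from an idea of Druskin, Moskow and Zaslavsky [DMZ]. The Gramian of wave snapshots is computed from the data by the cosine addition formula. A causal transfer of snapshots that preserves this Gramian then has an error governed by the best causal approximation by snapshots. They use this to approximate internal waves for an unknown potential. We use it to transfer localized waves between two unknown manifolds. This is also close to the boundary control method [BK], from which we take localization by arrival times.

The main work is the approximation estimate, which is dual to unique continuation. We use Gaussian regularization in time [R, T], propagation of exponentially small bounds as in [LL], and the quadratic weight of [FO]. The new point is a local step that is *uniform under Lorentz boosts*. It applies on long thin boxes along the light cone. Consequently $O(|\log h|)$ iterations, rather than a power of $1/h$, reach distance $h$ from the cone.

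## 2. Preliminaries

Unlabelled norms of functions are $L^2$ norms, and $\|\cdot\|_\Omega$ is the norm of $L^2(\Omega)$. Let $G_\sigma$ be convolution in $t$ with the Gaussian density of variance $\sigma$. It is a contraction and commutes with $P$. If $\Omega'$ contains all time translates of $\Omega$ by less than $l$, then
$$\|G_\sigma w\|_\Omega\le\|w\|_{\Omega'}+e^{-l^2/(2\sigma)}\|w\|.\tag{1}$$

**Lemma 5.** Let $f$ be a holomorphic Banach space valued function with $\|f\|\le\mu_1$ on $|z|\le\rho$ and $\|f\|\le\mu_0\le\mu_1$ on $[-\rho,\rho]$. Then
$$\|f(z)\|\le\mu_0(\mu_1/\mu_0)^{2|z|/\rho},\qquad \|f'(0)\|\le 2e\rho^{-1}\mu_0\big(1+\log(\mu_1/\mu_0)\big).$$

*Proof.* The function $\log\|f\|$ is subharmonic. In either half-disc, the harmonic measure of the semicircle is at most $\frac4\pi\arctan(|z|/\rho)\le2|z|/\rho$. This proves the first bound. Cauchy's estimate at radius $\rho/(2+2\log(\mu_1/\mu_0))$ gives the second. ∎

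The next lemma adapts the Hopf lemma argument used for Kashiwara's watermelon theorem; see [Sj].

**Lemma 6.** For each $\gamma\in(0,1/2]$ there is $e_0\in(0,\gamma^2/2]$ with the following property. Let $\nu\in[\gamma,1]$, and let $H$ be subharmonic near the disc $|\xi+i\xi'|\le3$. If on this disc
$$H(\xi+i\xi')\le\tfrac12(\xi'^2-\xi_-^2)+e_0,\qquad H(\xi)\le\nu\xi+\tfrac12\nu^2-\gamma^2,$$
then $H(0)\le-e_0$.

*Proof.* The function $k=H+\frac12(\xi^2-\xi'^2)-e_0$ is subharmonic and satisfies $k\le\xi_+^2/2$. On $[-\nu-\gamma,-\nu]$ we have $k\le(\xi+\nu)^2/2-\gamma^2\le-\gamma^2/2$. This interval contains one of finitely many intervals $I\subset[-2,-\gamma]$ depending only on $\gamma$.

Compare $k$ with the harmonic measure of $I$ in the left half-disc slit along $I$. Hopf's lemma gives $k\le-c|\xi|$ for $\xi\le0$ and $|\xi+i\xi'|\le c$, where $c=c(\gamma)$. Averaging over the circle of radius $c$ gives $k(0)\le c^2/8-c^2/\pi$. Choose $e_0$ so that this is at most $-2e_0$. ∎

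## 3. A local step, uniform under boosts

Fix $r_*\le1$, depending on $K,i_0$, such that every distance function $r=d(\cdot,x_0)$ is smooth with $|\operatorname{Hess}r|\le2/r$ for $0<r\le2r_*$. Take
$$0<r_1\le r_*,\qquad a,b>0,\qquad a+b\le r_1/(16n).$$
For $t_1\in\mathbb R$, define
$$p=\frac{r-r_1+(t-t_1)}a,\qquad q=\frac{r-r_1-(t-t_1)}b,\qquad B_\rho=\{(t,x):|p|,|q|<\rho\}.$$
The ratio $a/b$ is arbitrary. Put
$$\kappa=\frac{ab}{a+b},\qquad\beta=\frac b{a+b},\qquad Y=\kappa\partial_t=\beta\partial_p-(1-\beta)\partial_q,\qquad\phi=(1-p)(1-q).$$

**Lemma 7.** There is an absolute constant $C_1\ge1$ such that, for $\tau\ge\tau_0(\|V\|_\infty)$ and $v\in H^2$ compactly supported in $B_{1/2}$,
$$\tau\|v\|\le C_1\big(\|e^{\tau\phi}Pe^{-\tau\phi}v\|+\|Yv\|\big).$$

*Proof.* We may take $v$ real. Put $y=r_1-r+(a+b)/2$ and $t'=t-t_1-(a-b)/2$, so that $ab\phi=y^2-t'^2$. Let
$$Z=y\nabla y+t'\partial_t=-(1-p)\partial_p-(1-q)\partial_q.$$
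Then $Z\phi=2\phi$ and $\operatorname{div}Z=2+y\Delta y$. In the box, $0<y<a+b$ and $r\ge r_1/2$. Hence $|y\operatorname{Hess}y|\le1/(4n)$ and $|y\Delta y|\le1/4$.

With $\Box=\Delta-\partial_t^2$, direct conjugation gives
$$-\tfrac{ab}4e^{\tau\phi}Pe^{-\tau\phi}v=\mathcal Lv+O(\tau)v,\qquad \mathcal L=\tfrac{ab}4\Box-\tau Z+\tau^2\phi .$$
Write $\nabla'$ for the gradient tangent to the spheres, and note that $\frac{ab}4(v_r^2-v_t^2)=v_pv_q$. Pair the three terms of $\mathcal Lv$ with $-(Zv+\frac32v)$ and integrate by parts. The first gives
$$\int \frac{3-y\Delta y}2\,v_pv_q+\frac{ab}4\Big(\frac{1-y\Delta y}2|\nabla'v|^2+y\operatorname{Hess}y(\nabla'v,\nabla'v)\Big)\ \ge\ -2\int|v_pv_q|.$$
The second gives at least $\tau\|Zv\|^2-2\tau\|v\|^2$. The third gives
$$\frac{\tau^2}2\int(1+y\Delta y)\phi v^2\ge\frac{3}{32}\tau^2\|v\|^2.$$

The determinant of $Z,Y$ in the coordinates $p,q$ is $(1-p)(1-\beta)+(1-q)\beta\ge1/2$. Thus $|v_p|+|v_q|\le C(|Zv|+|Yv|)$ with $C$ absolute. For large $\tau$, Cauchy–Schwarz and absorption give
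$$\tau\|Zv\|^2+\tau^2\|v\|^2\le C\tau^{-1}\|\mathcal Lv\|^2+C\|Yv\|^2.$$
The term $O(\tau)v$ contributes $O(\tau)\|v\|^2$ to the right side and is also absorbed. ∎

**Proposition 8.** There is an absolute constant $c_0\in(0,1/8)$ such that the following holds for $\lambda\ge\max(\lambda_0,1/\kappa)$, where $\lambda_0=\lambda_0(n,\|V\|_\infty)$. If $\|w\|_{H^1(\mathbb R\times X)}+\|Pw\|\le1$ and
$$\|w\|_{B_1\cap\{p+q<-c_0\}}+\|Pw\|_{B_1}\le e^{-\lambda},$$
then $\|G_{\kappa^2/\lambda}w\|_{B_{c_0}}\le e^{-c_0\lambda}$.

*Proof.* Reversing time if necessary, assume $\nu:=2\beta-1\ge0$. Put $\gamma=1/(32eC_1)$ and take $e_0$ from Lemma 6. Let $\epsilon$ be a sufficiently small absolute constant, and set
$$c_0=e_0\epsilon^2,\qquad\tau=\epsilon\lambda,\qquad\Lambda=\epsilon^2\lambda .$$
All estimates below are for large $\lambda$. Write
$$m=p+q,\qquad\varphi=\phi-1=pq-m,\qquad U=G_{\kappa^2/\lambda}w,\qquad v=e^{\tau\varphi}U.$$

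A time translation by $\kappa s$ changes $m$ by $\nu s$, and changes $p,q$ by at most $|s|$. If $g$ is the Gaussian density of variance $1/\lambda$, then
$$U(\cdot+\kappa z)=\int g(s-z)\,w(\cdot+\kappa s)\,ds,\qquad |g(s-z)|=e^{\lambda(\operatorname{Im}z)^2/2}g(s-\operatorname{Re}z).\tag2$$
In particular, $U$ and $v$ are entire in time.

*Step 1: a first bound.* We claim that
$$\big\|e^{\tau\varphi}G_{\kappa^2/\lambda}|w|\big\|_{B_{1/2}}\le e^{\Lambda(\nu^2/2+4\epsilon)}.\tag3$$
Since $\varphi\le2$ on $B_{1/2}$, the parts of $w$ in $B_1\cap\{m<-c_0\}$ and outside $B_1$ contribute at most $e^{2\tau}(e^{-\lambda}+e^{-\lambda/8})\le1$.

If a point of $B_{1/2}$ is translated by $\kappa s$ into $\{m\ge-c_0\}$, then $-m\le c_0+\nu|s|$ at that point. Consequently, at that point,
$$\varphi\le-m+m^2/4\le\nu|s|+s^2/2+2c_0.$$
By Minkowski's inequality, the remaining part of $w$ contributes at most
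$$e^{2c_0\tau}\int g(s)e^{\tau(\nu|s|+s^2/2)}ds\le4\exp\Big(2c_0\tau+\frac{\Lambda\nu^2}{2(1-\epsilon)}\Big)\le4e^{\Lambda(\nu^2/2+3\epsilon)}.$$
This proves (3).

*Step 2: cutoff errors.* Let $\chi=\chi(p,q)\in[0,1]$ equal $1$ on $B_{1/8}$ and be supported in $B_{1/4}$. We claim that
$$\|e^{\tau\varphi}P(\chi U)\|+\|v\|_{B_{1/2}\setminus B_{1/8}}\le e^{-\Lambda}.\tag4$$
On $B_{1/2}\setminus B_{1/8}$ we have $\varphi\le-m+m^2/2-1/128$. So at each point of this set, either $\varphi\le-c_1$ or $m\le-c_1$, where $c_1=1/400$.

By (1), $\|PU\|_{B_{1/2}}$ and $\|U\|_{B_{3/4}\cap\{m<-c_1/2\}}$ are at most $e^{-c\lambda}$, with $c$ absolute. Also $\|U\|_{H^1}\le1$. The equation and $\kappa^{-1}\le\lambda$ give $\|(\Delta+\partial_t^2)U\|\le\lambda^C$. Integrating $U(\Delta+\partial_t^2)U$ against a cutoff therefore gives
$$\|U\|_{H^1(B_{1/2}\cap\{m\le-c_1\})}\le\lambda^Ce^{-c\lambda/2}.$$
The coefficients of $[P,\chi]$ are at most $\lambda^C$. Thus the left side of (4) is at most $\lambda^C(e^{-c_1\tau}+e^{2\tau-c\lambda/2})$. This proves (4) for small $\epsilon$.

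*Step 3: a strict improvement.* Let $\mu_0=\|v\|_{B_{1/2}}$. We claim that
$$\mu_0\le e^{\Lambda(\nu^2/2-2\gamma^2)}.\tag5$$
This is clear if $\mu_0\le2e^{-\Lambda}$. Otherwise (4) gives $\|\chi v\|\ge\mu_0/2$, and Lemma 7 applied to $\chi v$ yields
$$\|\chi Yv\|\ge\tau\mu_0/(4C_1).$$

Apply Lemma 5 to $f(z)=\chi\, v(\cdot+\kappa z)$ on $|z|\le\gamma\epsilon$. On the real diameter, $\|f\|\le\mu_0$. An imaginary translation increases $\operatorname{Re}\varphi$ by at most $(\operatorname{Im}z)^2/4$. By (2) and (3), we may therefore take $\mu_1=e^{\Lambda(\nu^2/2+4\epsilon+\gamma^2)}$. Since $f'(0)=\chi Yv$, we obtain
$$1+\log(\mu_1/\mu_0)\ge\frac{\gamma\epsilon\tau}{8eC_1}=4\gamma^2\Lambda.$$
This implies (5).

*Step 4: conclusion.* Consider the subharmonic function
$$H(\zeta)=\Lambda^{-1}\log\|U(\cdot+\kappa\epsilon\zeta)\|_{B_{c_0}}.$$
For real $|\xi|\le3$, we have $\varphi\ge-\nu\epsilon\xi-18\epsilon^2$ on the translate of $B_{c_0}$ by $\kappa\epsilon\xi$. If $18\epsilon\le\gamma^2$, then (5) gives
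$$H(\xi)\le\nu\xi+\nu^2/2-\gamma^2.$$
For $\nu<\gamma$, this already gives $H(0)\le-e_0$.

Suppose $\nu\ge\gamma$. By (2), $H(\xi+i\xi')\le\xi'^2/2$ everywhere. For $-1/2\le s\le-3c_0/\gamma$, the translate of $B_{c_0}$ by $\kappa s$ lies in $B_1\cap\{m<-c_0\}$. Hence, for $-3\le\xi<0$,
$$e^{\Lambda H(\xi+i\xi')}\le e^{\Lambda\xi'^2/2}\Big(e^{-\lambda}+e^{-\lambda/32}+e^{-\Lambda(|\xi|-3\epsilon/\gamma)_+^2/2}\Big).$$
For $\epsilon\le\gamma e_0/10$, the hypotheses of Lemma 6 hold. So in both cases $H(0)\le-e_0$, which is the assertion. ∎

## 4. Reaching the cone

Write $\mathcal D(o,T)=\{|t|+d(x,o)<T\}$.

**Proposition 9.** There is $N=N(n)$ with the following property. Let $T\le T_0$, let $h$ be small in terms of $T_0,\|V\|_\infty$ and the a priori bounds, and let $0<\sigma\le h^{15}$. If $\|u\|_{H^1(\mathbb R\times X)}+\|Pu\|\le1$ and
$$\|u\|_{\mathcal D(o,T)\cap\{d(x,o)<h\}}+\|Pu\|_{\mathcal D(o,T)}\le e^{-h^{-N}/\sigma},$$
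then $\|G_\sigma u\|_{\mathcal D(o,T-h)}\le e^{-h^9/\sigma}$.

*Proof. Step 1: a level function.* For $|s|<T$, put
$$F(s)=\log\frac{T+s}{T-s}+\frac s{r_*},\qquad\ell=1/F'.$$
The function $\ell$ is even, and it is 1-Lipschitz because $|F''|\le F'^2$. Moreover
$$\tfrac13\min(T-|s|,r_*)\le\ell(s)\le\min(T-|s|,r_*).$$
On the triangle $\{(t,\rho):\rho>0,\ |t|+\rho<T\}$, define
$$\Psi=F(\rho+t)+F(\rho-t)=\int_{t-\rho}^{t+\rho}\frac{ds}{\ell(s)},\qquad\theta=\theta_0\min(1,\Psi),$$
$$a=\theta\ell(\rho+t),\qquad b=\theta\ell(\rho-t),\qquad\kappa=\frac{ab}{a+b},\qquad r_1=\min(\rho/3,r_*),$$
where $\theta_0=\min(c_0/4,1/(400n))$.

If $l=\ell(\rho\pm t)\ge4\rho$, then $\ell\ge l/2$ on $[t-\rho,t+\rho]$, and so $\Psi l\le4\rho$. It follows that in all cases $a,b\le\theta_0\min(4\rho,r_*)$. Hence $a+b\le r_1/(16n)$, as Section 3 requires.

Let $(t',\rho')$ be given by
$$\rho'+t'=\rho+t+ap,\qquad\rho'-t'=\rho-t+bq,\qquad|p|,|q|<1.\tag6$$
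Since $\ell$ is 1-Lipschitz, $|\Psi(t',\rho')-\Psi-\theta(p+q)|\le2\theta^2$. Consequently $\kappa(t',\rho')\ge\kappa/2$ and $\rho'\ge\rho/2$. With $c_2=c_0\theta_0/2$, we also get
$$p+q<-c_0\quad\Longrightarrow\quad\Psi(t',\rho')\le\Psi-c_2\min(1,\Psi).\tag7$$

*Step 2: the levels.* Put
$$\Psi_0=h/4,\qquad\Psi_{j+1}=\Psi_j+c_2\min(1,\Psi_j),\qquad\mathcal T_j=\{\rho\ge h/4,\ \Psi\le\Psi_j\}.$$
Since $\Psi\ge2\rho$, the set $\mathcal T_0$ is empty. Let $J$ be the first index with $\Psi_J\ge2\log(4T_0/h)+2T_0/r_*$. For small $h$ we have $J\le C(n)|\log h|$. The set $\mathcal T_J$ contains all points with $\rho\ge h/4$ and $|t|+\rho\le T-h/2$.

We also have $\Psi\ge\log\big(2\rho/(T-|t|-\rho)\big)$. On $\mathcal T_J$ this gives $T-|t|-\rho\ge ch^3$, and hence
$$ch^4\le\kappa\le1.\tag8$$

Let $s_j=(8/c_0)^js_0$ and $\sigma_j=s_0+\dots+s_j\le2s_j$, with $s_0$ chosen so that $\sigma_J=\sigma$. Since $J\le C(n)|\log h|$, we can choose $N=N(n)$ with $2/s_0\le h^{-N}/\sigma$. The data in the hypothesis are then at most $e^{-2/s_0}$.

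*Step 3: induction.* Put $u_j=G_{\sigma_j}u$ and $Q(t,x)=(t-h^5,t+h^5)\times B(x,h^5)$. We prove
$$\|u_j\|_{Q(t,x)}\le e^{-c_0\kappa(t,\rho)^2/s_j}\quad\text{whenever }(t,\rho)\in\mathcal T_j,\ d(x,o)\le\rho.\tag9$$
For $j=0$ there is nothing to prove. Assume (9) for $j$, take $(t,\rho)\in\mathcal T_{j+1}$, and put $\lambda=\kappa^2/s_{j+1}$. By (8), $ch^{-7}\le\lambda\le1/s_0$.

If $\rho\le h/2$, all time translates of $Q(t,x)$ by less than $\kappa$ lie in the observation set. Then (1) gives
$$\|u_{j+1}\|_{Q(t,x)}\le e^{-2\lambda}+e^{-\lambda/4}\le e^{-c_0\lambda}.$$

Suppose $\rho>h/2$. Choose $x_0$ with $d(x_0,x)=r_1$ and $d(x_0,o)\le\rho-r_1$. If $d(x,o)\ge r_1$, take it on a minimizing geodesic from $x$ to $o$. Otherwise any point at distance $r_1$ from $x$ works. Form the box $B_1$ from $x_0,r_1,a,b$ and $t_1=t$.

For $(t',x')\in B_1$, put $\rho'=\rho-r_1+d(x',x_0)$. Then $d(x',o)\le\rho'$ and (6) holds. If $p+q<-c_0$, then $(t',\rho')\in\mathcal T_j$ by (7). Thus (9) gives
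$$\|u_j\|_{Q(t',x')}\le e^{-c_0\kappa^2/(4s_j)}=e^{-2\lambda}.$$
Covering by polynomially many such cylinders, we obtain
$$\|u_j\|_{B_1\cap\{p+q<-c_0\}}\le h^{-C}e^{-2\lambda}.$$
The time translates of $B_1$ by less than $\kappa$ lie in $\mathcal D(o,T)$, so (1) gives $\|Pu_j\|_{B_1}\le2e^{-2\lambda}$.

Proposition 8 now applies to $u_j$. Since $u_{j+1}=G_{\kappa^2/\lambda}u_j$ and $Q(t,x)\subset B_{c_0}$, it proves (9) for $j+1$.

Finally, (8), (9) and a covering give
$$\|u_J\|_{\mathcal D(o,T-h)}\le h^{-C}e^{-ch^8/\sigma}\le e^{-h^9/\sigma}.\qquad∎$$

### Proof of Theorem 4

It suffices to treat small $h$. Choose a cutoff $\chi$ supported in $\mathcal D_T$, equal to $1$ on $\mathcal D_{T-h}$, with $|\nabla^j\chi|\le Ch^{-j}$ for $j\le2$. Then $w=ch^2\chi u$ satisfies $\|w\|_{H^1}+\|Pw\|\le1$.

Put $\sigma=h^{-N}/|\log\delta|$. If $\sigma>h^{15}$, the first estimate is trivial for $N'\ge N+15$. Otherwise, for each ball $B(o,h)\subset\omega$, Proposition 9 bounds $U=G_\sigma w$ by $e^{-h^9/\sigma}$ on $\mathcal D(o,T-2h)$.

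Let $\Omega=\mathcal D(o,T-3h)$. On $|z|\le4h^5$ we have $\|U(\cdot+z)\|\le e^{8h^{10}/\sigma}$. Lemma 5 therefore gives
$$\|U(\cdot+z)\|_\Omega\le e^{-h^9/(3\sigma)}\qquad(|z|\le h^5).$$
Put $k_0=\lfloor h^{10}/\sigma\rfloor$ and
$$\tilde w=\sum_{k<k_0}\frac{(-\sigma\partial_t^2/2)^k}{k!}U .$$
By Cauchy's estimate, the $k$th term has norm at most $(\sigma k/h^{10})^ke^{-h^9/(3\sigma)}$ on $\Omega$. Hence
$$\|\tilde w\|_\Omega\le k_0e^{-h^9/(3\sigma)}\le C\sigma h^{-9}.$$

At time frequency $\xi$, the multiplier taking $w$ to $w-\tilde w$ is the probability that a Poisson variable of mean $\sigma\xi^2/2$ is at least $k_0$. By Markov's inequality it is at most $\min(1,\sigma\xi^2/(2k_0))\le\sigma h^{-5}|\xi|$. Thus $\|w\|_\Omega\le C\sigma h^{-9}$.

At most $Ch^{-n}$ such sets $\Omega$ cover $\mathcal D_{T-Ch}$. Rescaling $h$ proves the first estimate.

The domain $\mathcal D_T$ satisfies an interior cone condition. Indeed, if $|t|\ge T/3$, use the time direction. If $d(x,\omega)\ge T/3$, use a minimizing geodesic to $\omega$. The remaining points are far from the boundary. So $H^1(\mathcal D_T)$ embeds in $L^{2(n+1)/(n-1)}$.

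The layer $\mathcal D_T\setminus\mathcal D_{T-h}$ has measure $O(h)$, by integration in $t$. The norm of $u$ on it is therefore $O(h^{1/(n+1)})$. Taking $h=|\log\delta|^{-1/(N'+1)}$ proves the second estimate. ∎

## 5. Snapshots, Gramians and arrival times

From now on $V=0$. Assume $\operatorname{err}(M_1,M_2)\le\delta$, with $\delta$ small. With $N$ from Proposition 9, define $s,h,\sigma,A,E$ by
$$s=|\log\delta|^{-1/3}=h^{N+19},\qquad\sigma=h^{15},\qquad A=e^{h^{-N-16}},\qquad E=e^{-h^{-2}}.$$
On each manifold put
$$S=e^{-(\sigma+s)L/2},\qquad Wf=\int\cos(t\sqrt L)e^{-sL/2}R^*f(t)\,dt,$$
where $f\in L^2((-D-2,D+2)\times\Gamma)$. Thus $Wf$ is a superposition of smoothed snapshots.

We use repeatedly that
$$G_\sigma\cos(t\sqrt L)=\cos(t\sqrt L)e^{-\sigma L/2}.$$
Together with finite propagation speed, this shows that $S$ enlarges supports by at most $h$, up to an operator of norm $O(E)$.

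**Lemma 10 (the Gramians agree).** If $\|f\|,\|f'\|\le A$ and $|t|\le2$, then
$$\big|\langle\cos(t\sqrt{L_1})W_1f,W_1f'\rangle-\langle\cos(t\sqrt{L_2})W_2f,W_2f'\rangle\big|\le E^2.$$

*Proof.* Let $\mathcal G_i(t)=R_i\cos(t\sqrt{L_i})e^{-sL_i}R_i^*$. By the cosine addition formula, the $i$th inner product is
$$\frac14\sum_{\pm,\pm}\iint\langle\mathcal G_i(t\pm t'\pm t'')f(t'),f'(t'')\rangle\,dt'dt''.$$

The function $\mathcal H(\zeta)=R_1e^{-\zeta L_1}R_1^*-R_2e^{-\zeta L_2}R_2^*$ is holomorphic on $\operatorname{Re}\zeta>s/4$. By the trace inequality its norm there is at most $C/s$. In this half-plane slit along $[1,2]$, the harmonic measure of the slit is at least $cs$ on $|\zeta-s|\le s/2$, by Hopf's lemma. So $\|\mathcal H\|\le Cs^{-1}\delta^{cs}$ on that disc.

Now $\mathcal G_1(t)-\mathcal G_2(t)=\sum_k t^{2k}\mathcal H^{(k)}(s)/(2k)!$. Cauchy's estimate gives
$$\|\mathcal G_1(t)-\mathcal G_2(t)\|\le Cs^{-1}e^{2t^2/s}e^{-c/s^2}\le e^{-1/s}\qquad(|t|\le2D+6).$$
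Finally, $CA^2e^{-1/s}\le E^2$. ∎

For $k:\Gamma\to[0,\infty)$, define the arrival time and the source set
$$\rho_k(x)=\inf_{z\in\Gamma}\big(d_M(x,z)+k(z)\big),\qquad\Sigma(k,T)=\{(t,z):|t|+k(z)<T\}.$$
We use the following family $\mathcal K$ of functions $k$, where $C_*$ is a large uniform constant.

- In case (I), take $k_z=C_*|\cdot-z|$ for $|z|\le r_0/2$. Then $\rho_{k_z}=d(\cdot,z)$.
- In case (B), take $k=0$ and $k_z=C_*^{-1}\min(d_\Gamma(\cdot,z),1)$ for $z\in\Gamma$. Projection in the collar shows that these functions are 1-Lipschitz for $d_X$.

The family is the same for $M_1$ and $M_2$. It has an $h$-net in the supremum norm with at most $Ch^{-n}$ elements. Each $\rho_k$ is 1-Lipschitz in $x$ and in $k$, and is at most $D+1$.

**Lemma 11 (causality and causal approximation).** Let $k\in\mathcal K$ and $T\le D+2$.

(a) If $f$ is supported in $\Sigma(k,T)$ and $\|f\|\le A$, then $\|Wf\|_{\{\rho_k>T+h\}}\le E$.

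(b) There is a uniform $C_0$ with the following property. If $\|v\|\le1$ and $v$ is supported in $\{\rho_k\le T-C_0h\}$, then there is $f$ supported in $\Sigma(k,T)$ with $\|f\|\le A$ and $\|Wf-Sv\|\le E$.

*Proof.* For $\|u_0\|=1$, put $u(t)=\cos(t\sqrt L)e^{-sL/2}u_0$. Then $W^*u_0=Ru$, and $\|u\|_{H^1}\le h^{-C}$ on bounded time intervals.

(a) Let $u_0$ be supported in $\{\rho_k>T+h\}$. By finite propagation speed and the Gaussian tail bound, the norm of $u$ on $\{|t|+\rho_k<T+h/2\}$ is at most $Ce^{-h^2/(8s)}$. Apply the trace inequality $\|Rw\|^2\le C\|w\|\|w\|_{H^1}$ to a cutoff of $u$. Since $\rho_k\le k$ on $\Gamma$, this gives
$$\|Ru\|_{\Sigma(k,T)}\le h^{-C}e^{-h^2/(16s)}\le E/A.$$
Duality proves (a).

(b) We first show that, for arbitrary $u_0$ of norm one,
$$\|Ru\|_{\Sigma(k,T)}\le A^{-1}\quad\Longrightarrow\quad\|Su_0\|_{\{\rho_k\le T-C_0h\}}\le E.\tag{10}$$

In case (I), with $k=k_z$, put $\tilde u=u$, $o=z$ and $T'=T-Ch$. Then $(-T',T')\times B(o,h)\subset\Sigma(k,T)$.

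In case (B), extend $u$ to $X$ by
$$\tilde u(t,z,x_n)=\chi(x_n/h)u(t,z,0)\qquad(x_n<0),$$
where $\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$. By the Neumann condition, $\tilde u\in H^2_{\rm loc}$. Elliptic regularity bounds $u$ in $H^3$ near $\Gamma$ by $h^{-C}$, and hence bounds $Ru$ in $H^{5/2}$ by $h^{-C}$. Interpolation after a cutoff gives
$$\|Ru\|_{H^2(\Sigma(k,T-h))}\le h^{-C}A^{-1/5}.$$
For $z\in\Gamma$, put $o=(z,-2h)$ and $T'=T-k(z)-4h$. If $(t,z',x_n)\in\mathcal D(o,T')$ and $-h<x_n<0$, then
$$|t|+k(z')\le|t|+k(z)+d_X(z,z')<T-h.$$
Thus $\|P\tilde u\|_{\mathcal D(o,T')}\le h^{-C}A^{-1/5}$. Also $\tilde u=0$ over $B(o,h)$.

In either case, multiply $\tilde u$ by a time cutoff equal to $1$ for $|t|\le D+3$, and normalize it by a power of $h$. Since $h^{-C}A^{-1/5}\le e^{-h^{-N}/\sigma}$, Proposition 9 applies. It bounds $\cos(t\sqrt L)Su_0$ by $h^{-C}e^{-h^{-6}}$ on $\mathcal D(o,T'-h)\cap(\mathbb R\times M)$. The error from the time cutoff is smaller than this.

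The trace inequality in $t$ now gives $\|Su_0\|_{M\cap B(o,T'-2h)}\le e^{-h^{-5}}$. In case (I), this proves (10). In case (B), sum over an $h$-net of points $z\in\Gamma$.

Since $\|S\|\le1$, (10) implies that for all $u_0$,
$$|\langle Sv,u_0\rangle|\le A\|W^*u_0\|_{\Sigma(k,T)}+E\|u_0\|.$$
By Hahn–Banach, $Sv=Wf+e$ with $f$ supported in $\Sigma(k,T)$, $\|f\|\le A$ and $\|e\|\le E$. ∎

**Lemma 12 (arrival times locate points).** Let $0<\epsilon\le1$.

(a) Fix $0<r\le i_0/2$, and let $o,z\in X$ satisfy $d(o,z)=r$. Suppose $d(z,x)$ and $d(z,x')$ are bounded and differ by at most $\epsilon$. Suppose also that $d(o,\cdot)\ge r+d(z,\cdot)-\epsilon$ at both $x$ and $x'$. Then $d(x,x')\le C\sqrt\epsilon$.

(b) If $x,x'\in M$ and $|\rho_k(x)-\rho_k(x')|\le\epsilon$ for all $k\in\mathcal K$, then $d_M(x,x')\le C\sqrt\epsilon$.

*Proof.* (a) Let $\xi$ be the unit velocity at $z$ of the geodesic from $o$. Let $\vartheta$ be its angle with a minimizing geodesic from $z$ to $x$, whose length is $l$. Put $l_1=\min(l,r)$.

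By Toponogov's hinge comparison, cutting the corner at distance $l_1$ on both sides of $z$ saves at least $cl_1\vartheta^2$ in length. So $l_1\vartheta^2\le C\epsilon$. The Jacobi equation then gives
$$d(x,\exp_z(l\xi))\le Cl\vartheta\le C\sqrt\epsilon.$$
The same holds for $x'$, which proves (a).

(b) We may assume $\epsilon$ is small. In case (I), choose $o$ with $|o|=r_0/4$ and $d(o,x)\ge r_0/4$; one of any two antipodal points works. Take $z$ at distance $r_0/4$ from $o$ on a minimizing geodesic to $x$, and apply (a).

In case (B), let $z$ be a boundary point nearest to $x$, and put $l=\rho_0(x)=\rho_{k_z}(x)$. Then $\rho_0(x')\ge l-\epsilon$, and some $z'\in\Gamma$ satisfies $d_M(x',z')+k_z(z')\le l+\epsilon$. Hence $k_z(z')\le2\epsilon$, and so $|d_X(x',z)-l|\le C\epsilon$. For a small fixed $r$, the point $o=(z,-r)$ satisfies $d_X(o,\cdot)\ge r+\rho_0$ on $M$. Apply (a) in $X$. ∎

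## 6. Proof of Theorem 1 and Corollary 2

*Step 1: transferring a bump.* For $x\in M_1$, let $v_x$ be the $L^2$-normalized indicator function of $B(x,h)$. For each $k\in\mathcal K$, Lemma 11(b) gives $f_{x,k}$ with
$$\operatorname{supp}f_{x,k}\subset\Sigma(k,\rho^1_k(x)+Ch),\qquad\|f_{x,k}\|\le A,\qquad W_1f_{x,k}=Sv_x+O(E).$$
Fix one of these sources, call it $f_x$, and define
$$w_x=SW_2f_x\in L^2(M_2).$$
Lemma 10 gives $\|W_2f_x\|\le2$ and $W_2f_{x,k}=W_2f_x+O(E)$ for every $k$.

The operator $S^2$ is a Gaussian average of cosines whose tail beyond time $1$ is $O(E)$. So Lemma 10 also gives
$$\langle\cos(t\sqrt{L_2})w_x,w_y\rangle=\langle\cos(t\sqrt{L_1})S^4v_x,v_y\rangle+O(E)\qquad(|t|\le1).\tag{11}$$
Taking $t=0$, $y=x$, and projecting $v_x$ onto the constants, we get $\|w_x\|^2\ge ch^n$.

*Step 2: the transferred bump is localized.* We claim that for every $k\in\mathcal K$,
$$\|w_x\|_{\{|\rho_k^2-\rho_k^1(x)|>Ch\}}=O(E).\tag{12}$$
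On $\{\rho_k^2>\rho_k^1(x)+Ch\}$, this follows from Lemma 11(a) applied to $f_{x,k}$.

For the other side, put $T=\rho_k^1(x)-4h$. Let $v'$ be any unit vector supported in $\{\rho_k^2\le T-C_0h\}$. By Lemma 11(b), $Sv'=W_2f'+O(E)$, with $f'$ supported in $\Sigma(k,T)$ and $\|f'\|\le A$. Lemma 10 gives $\|W_1f'\|\le2$ and
$$\langle w_x,v'\rangle=\langle W_2f_x,W_2f'\rangle+O(E)=\langle Sv_x,W_1f'\rangle+O(E).$$
Up to $O(E)$, the function $W_1f'$ is supported in $\{\rho^1_k\le\rho_k^1(x)-3h\}$, while $Sv_x$ is supported in $\{\rho_k^1\ge\rho_k^1(x)-2h\}$. This proves (12).

For a large uniform constant $C_2$, write $x\sim x'$ if
$$|\rho_k^1(x)-\rho_k^2(x')|\le C_2h\quad\text{for all }k\in\mathcal K,$$
and put $Y_x=\{x'\in M_2:x\sim x'\}$. Summing (12) over an $h$-net of $\mathcal K$ gives
$$\|w_x\|_{M_2\setminus Y_x}=O(h^{-n}E).\tag{13}$$
Since $\|w_x\|^2\ge ch^n$, the set $Y_x$ is nonempty. By Lemma 12, its diameter is at most $C\sqrt h$. Exchanging $M_1$ and $M_2$ shows that every point of $M_2$ also has a partner. Thus $\sim$ is a correspondence.

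*Step 3: short distances.* Put $l=h^{1/5}$. Let $x,y\in M_1$ satisfy $d:=d_{M_1}(x,y)\le l$, and suppose both are at distance at least $4l$ from the boundary, if there is one. Put
$$\Theta=\min(\operatorname{dist}(Y_x,Y_y),2l).$$
By (13) and finite propagation speed, both sides of (11) are $O(h^{-n}E)$ for $|t|<\Theta$. Average the inner product on the right against the Gaussian of variance $h$. With $h'=h+4(\sigma+s)\in[h,2h]$, this yields
$$\langle e^{-h'L_1/2}v_x,v_y\rangle\le Ce^{-\Theta^2/(2h)}.$$

Let $X_1\in\mathcal X$ be the manifold containing $M_1$. The waves starting from $v_x$ in $M_1$ and in $X_1$ coincide for $|t|\le3l$. So the same bound holds with the heat semigroup of $X_1$.

By the Cheeger–Yau comparison theorem [CY], the heat kernel of $X_1$ dominates that of the space form of curvature $-K$. In particular it is at least $ce^{-\operatorname{dist}^2/(4t)}$ for times and distances at most $1$. Hence
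$$ch^ne^{-(d+2h)^2/(2h)}\le Ce^{-\Theta^2/(2h)}.$$
It follows that $\Theta\le d+h^{2/5}<2l$. Therefore
$$d_{M_2}(x',y')\le d_{M_1}(x,y)+2h^{2/5}\qquad(x\sim x',\ y\sim y').\tag{14}$$

*Step 4: all distances.* Join arbitrary $x,y\in M_1$ by a shortest path. In case (B), push it inward by $(z,x_n)\mapsto(z,\max(x_n,4l))$. This increases its length by $O(l)$ and moves its endpoints by at most $4l$. By Lemma 12(b), partners of the old and new endpoints are within $O(\sqrt l)$ of each other.

Divide the path into $O(1/l)$ pieces of length at most $l$, choose a partner for each division point, and add the inequalities (14). We obtain
$$d_{M_2}(x',y')\le d_{M_1}(x,y)+Ch^{1/10}\qquad(x\sim x',\ y\sim y').$$
The reverse inequality follows by symmetry. Thus $d_{GH}(M_1,M_2)\le Ch^{1/10}$. This is Theorem 1 with $\alpha=1/(30(N+19))$. ∎

*Proof of Corollary 2.* Uniformly in our classes, the standard Weyl bound and the trace inequality give
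$$\lambda_j\ge cj^{2/n}-C,\qquad\|R\varphi_j\|\le C(1+\lambda_j)^{1/2}.$$
Compare the series $Re^{-tL}R^*=\sum_je^{-t\lambda_j}R\varphi_j\otimes R\varphi_j$ term by term. This gives
$$\operatorname{err}(M_1,M_2)\le C\big(\delta+e^{-cJ^{2/n}}\big),$$
and Theorem 1 applies.

Closeness in the sense of [BILL] implies our hypothesis with $J=\lfloor1/\delta\rfloor$ and error $C\delta$.

In [BKL], the eigenvalues below $1/\delta$ are grouped into matching clusters of width at most $\delta$. The eigenfunctions in each cluster agree on $\Gamma$ up to $\delta$, after a unitary change of basis and a fixed rotation of the normal coordinates. Collapsing each cluster to one value changes $e^{-tL}$ by $O(\delta)$, and the cluster's spectral projector does not depend on the basis. So again $\operatorname{err}\le C\delta$. ∎

## 7. Proof of Theorem 3

We use Mandache's counting method [Ma]. Let $I=\mathbb R/10\mathbb Z$ in case (I) and $I=[-5,5]$ in case (B). Fix $\psi\in C_c^\infty(0,1)$ with $0\le\psi\le1$ and $\psi=1$ on $[1/4,3/4]$. On $I\times(\mathbb R/10\mathbb Z)^{n-1}$, consider the $2^m$ metrics
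$$dx_1^2+a(x_1)^2|dx'|^2,\qquad a=1+m^{-8}\sum_{j=0}^{m-1}\epsilon_j\psi\big(m(x_1-2)-j\big),\quad\epsilon_j\in\{0,1\}.$$
These manifolds $M_a$ satisfy uniform a priori bounds. In case (I), let $\Gamma$ be a small ball about $0$.

*Few members are close to a given one.* Put $\eta=m^{-20}$. Suppose a map $\Phi:M_a\to M_{a'}$ has distortion $O(\eta)$ and moves $0,e_1,\dots,e_n$ by $O(\eta)$.

The ball of radius $3/2$ about $0$ is Euclidean. By trilateration, $\Phi$ moves every point of the unit ball by $O(\eta)$. The lines $x'=\text{const}$ are minimizing for $0\le x_1\le3$. Lemma 12(a), with $o=(0,x')$ and $z=(1/2,x')$, then shows that $\Phi$ moves points with $2\le x_1\le3$ and $|x'|\le1/2$ by $O(m^{-10})$.

At $x_1=2+(j+\frac12)/m$, two points whose $x'$-coordinates are $1/(8m)$ apart have distance $(1+\epsilon_jm^{-8})/(8m)$. For large $m$, this forces $a=a'$.

Now fix one member $M$. For each member within Gromov–Hausdorff distance $\eta$ of $M$, choose a correspondence of distortion $O(\eta)$. Record partners of $0,e_1,\dots,e_n$ in an $\eta$-net of $M$. Two members with the same record admit a map $\Phi$ as above, and so are equal. Hence at most $C\eta^{-n(n+1)}$ members are within distance $\eta$ of $M$.

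*Many members have close data.* Put $l=|\log\delta|$. Eigenvalues above $4l$ contribute at most $\delta/4$ to $Re^{-tL}R^*$ for $t\in[1,2]$. There are at most $Cl^{n/2}$ other eigenvalues.

Choose each corresponding eigenfunction in the form $f(x_1)e(x')$, where $e$ belongs to a fixed real trigonometric basis and $-\Delta e=\mu e$ with $\mu\le Cl$. Near $\Gamma$ we have $f''=(\mu-\lambda)f$. The restriction to $\Gamma$ is therefore determined by $e$, $\lambda$, and two numbers of size at most $l^C$. These numbers are $f(0),f'(0)$ in case (I), and $f(\pm5)$ in case (B).

The dependence on these real parameters is Lipschitz with constant $e^{C\sqrt l}$. Rounding them to accuracy $\delta^2$ splits the family into at most $\exp(Cl^{n/2+1})$ classes, within each of which $\operatorname{err}\le\delta$.

Take $m=\lceil l^{n/2+2}\rceil$. For small $\delta$, some class has at least $2^{m/2}>C\eta^{-n(n+1)}$ members. Two of them are at Gromov–Hausdorff distance at least $\eta\ge c\,l^{-10n-40}$. ∎
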